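\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
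\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{A Universal Kulikov Model for Polarised K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every degree and for sufficiently divisible level, the universal polarised K3 surface extends over a smooth toroidal compactification of its moduli space to a flat projective family which has relatively trivial canonical bundle and is semistable away from the ADE singularities of its fibres. This extends the theorem of Kulikov and Persson--Pinkham to bases of arbitrary dimension. We also show that the ADE singularities cannot be removed. In contrast to families over curves, the universal family has no smooth model, projective or otherwise, over any alteration of its base. The same failure occurs for a very general net of quartic surfaces.
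\end{abstract}

\maketitle

\section{Introduction}

A Kulikov model is a degeneration of K3 surfaces over a disc whose total space is smooth with trivial canonical bundle, and whose central fibre is a reduced normal crossings divisor. By the theorem of Kulikov \cite{Kul} and Persson--Pinkham \cite{PP}, every projective degeneration of K3 surfaces acquires such a model after a finite base change.

Kulikov models need not be unique and need not be projective. Doran, Prebble, and Thompson \cite{DPT} examined how these two defects interact for Tyurin degenerations polarised by the lattice $H\oplus E_8\oplus E_8$. Over the single $1$-cusp of that moduli space they found eleven types of central fibre, related by flops, and realised all of them projectively. So neither the lattice theory of the cusp nor projectivity singles out a model.

This raises a global question. Can the choices nevertheless be made coherently, for all degenerations at once? In other words, does some compactification of the moduli space carry a projective family that is a Kulikov model at every point?
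\smallskip

Several partial answers are known. Friedman \cite{Fri}, Friedman--Scattone \cite{FS}, and Olsson \cite{Ols} constructed partial compactifications whose boundary divisors parametrise Kulikov surfaces. Alexeev and Engel \cite{AE} constructed Kulikov families along the open part of each toroidal boundary divisor, which they call $\lambda$-families. These constructions do not reach the intersections of the boundary divisors. Complete families are supplied by the theory of stable pairs, explicitly in \cite{AET,ABE} and in every degree in \cite{AE}, but their fibres are only semi-log canonical and the families are not semistable. Gross, Hacking, Keel, and Siebert have proposed another construction, using mirror symmetry; see \cite{HL} for an account. Recently Engel \cite{Eng} studied Kulikov models over bases of higher dimension, developing their deformation theory and combinatorics and giving examples.

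We answer the question in every degree. Our main result (Theorem \ref{thm:main}) states that, after adding a level structure, the universal polarised K3 surface extends over a smooth toroidal compactification to a flat projective family with relatively trivial canonical bundle. At each point this family is either smooth, or a deformation of an ADE singularity, or given by one of the semistable local models
\[ \{xy=t_1\},\qquad \{xyz=t_1\},\qquad \{xy=t_1,\ zw=t_2\}. \]
It is a K3 analogue of the compactified universal abelian varieties of Faltings and Chai \cite{FC}. By pulling it back we obtain a projective form of the Kulikov--Persson--Pinkham theorem over a base of any dimension, and a universal family for every lattice polarisation (Corollary \ref{cor:main}).

Over a curve one can go further and remove the ADE singularities by simultaneous resolution, at the cost of projectivity. Over a base of higher dimension this remains possible locally, after a finite cover, but we prove that it is impossible globally (Theorem \ref{thm:nosmooth}). In no degree does the universal family have a smooth model over any alteration, and neither does a very general net of quartics. Thus the literal analogue of Kulikov's theorem already fails over surfaces, and the ADE singularities in Theorem \ref{thm:main} are unavoidable.
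\smallskip

The construction has three stages. Semistable reduction and the minimal model program give a model over an alteration of the base, over which we have no control. Logarithmic deformation theory and the Torelli theorem turn this into models over \'etale charts of a toroidal compactification. These local models differ by flops, so they do not glue. We therefore subdivide them until they share a common cone complex, and show that the flops which remain cannot damage semistability.

The paper is arranged in the following way. Section \ref{sec:background} collects the facts we need about cone complexes and moduli. In Section \ref{sec:kulikov} we define our models and prove the non-existence theorem. We then develop two ways of producing models, by minimal model theory and by deformation theory. Section \ref{sec:construction} combines them to prove the main theorem.

\section{Background on polarised K3 surfaces}\label{sec:background}

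We work over the complex numbers and follow the terminology of \cite{KM,Kol} for singularities of pairs. An \emph{alteration} is a proper, surjective, generically finite morphism. We write $f$ for the structure morphism of any family when no confusion can arise.

\subsection{Cone complexes}

An \emph{snc pair} $(B,D)$ is a smooth variety with a reduced simple normal crossings divisor. A morphism $g\colon(T,E)\to(B,D)$ of pairs is required to satisfy $g^{-1}(D)\subset E$. The \emph{strata} of $(B,D)$ are $B$ itself and the irreducible components of intersections of components of $D$. They index the cones of a complex $\Sigma(B)$, which is \emph{regular}: each cone is spanned by a basis of its lattice. The nonzero integral points of $\Sigma(B)$ are the positive multiples of the \emph{lc places} of $(B,D)$, that is, of the divisorial valuations with log discrepancy zero. The same description applies to a dlt pair with reduced boundary.

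Projective subdivisions of the complex define projective toroidal modifications \cite{KKMS}. An \emph{alteration} of a complex is a subdivision followed by a passage to sublattices of finite index. On a regular complex, a linear function on one cone extends to a function that is linear on every cone, and cutting along its zero set is a projective subdivision. Consequently:
\begin{enumerate}[(C)]
\item Any finite collection of rational subdivisions of cones of a regular complex is refined by a regular projective subdivision of the whole complex.
\end{enumerate}

A map of regular complexes is \emph{semistable} if it takes each cone onto a cone and is surjective on the corresponding lattices. In our applications no ray is sent to zero. The following theorem is due to Abramovich--Karu \cite{AK} and Karu \cite{Kar} in relative dimension at most three, which is all we need, and to Adiprasito--Liu--Temkin \cite{ALT} in general.

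\begin{theorem}\label{thm:ssr}
\begin{enumerate}[(1)]
\item For a map of complexes $\Sigma\to\Sigma_B$, there are a projective alteration $\Sigma_B'\to\Sigma_B$ and a projective subdivision of $\Sigma\times_{\Sigma_B}\Sigma_B'$ which is semistable over $\Sigma_B'$.
\item Let $\calX\to B$ be a surjective morphism of projective varieties with geometrically integral generic fibre. There are a projective snc pair $(B',D')$, an alteration $B'\to B$, and a projective birational model $\calW\to B'$ of the pull-back of $\calX$, which is smooth over $B'\setminus D'$ and semistable at every point in the sense of Definition \ref{def:kulikov}.
\end{enumerate}
\end{theorem}

We also need to restore semistability after a base change without altering the new base. The next lemma is a variant of the triangulations of Cayley polytopes used in \cite{ALT}.

\begin{lemma}\label{lem:subdivide}
Let $\Sigma\to\Sigma_B$ be a semistable map which sends no ray to zero, and let $\Sigma_T\to\Sigma_B$ be any map of regular complexes. Then $\Sigma\times_{\Sigma_B}\Sigma_T$ has a projective subdivision which is semistable over $\Sigma_T$.
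\end{lemma}

\begin{proof}
Let $x_j$, $t_i$, and $y_a$ be the coordinate functions dual to the rays of $\Sigma$, $\Sigma_B$, and $\Sigma_T$. On the fibre product we have
\[ \sum_{j\in J_i}x_j=t_i=y_{a(i,1)}+\dots+y_{a(i,m_i)}, \]
where the sets $J_i$ are disjoint and indices may repeat on the right. Order each $J_i$. For $j\in J_i$ let $z_j$ be the sum of the $x_{j'}$ with $j'\in J_i$ and $j'\le j$, and let $S_{i,p}$ be the sum of the first $p$ terms on the right.

First cut along all the hyperplanes $z_j=S_{i,p}$ with $j\in J_i$. The functions
\[ w_{j,p}=\min\{\max\{z_j-S_{i,p-1},0\},\,y_{a(i,p)}\} \]
are then linear on each cone. Next cut along $w_{j,p}=w_{j',p'}$ whenever these two functions involve the same $y_a$. Both steps are projective.

A cone of the fibre product has integral coordinates consisting of its $y_a$ and those of its $z_j$ for which $j$ is not the last index of the cone in $J_i$. On a maximal cell we have $S_{i,p-1}\le z_j\le S_{i,p}$ for some $p$, and we may replace $z_j$ by $w_{j,p}$. The cell is then defined by one chain of inequalities $0\le w\le w'\le\dots\le y_a$ for each $a$. The successive differences in these chains form a basis of the dual lattice, and those in the $a$th chain sum to $y_a$. This is semistability.
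\end{proof}

\subsection{Moduli of polarised K3 surfaces}\label{sec:moduli}

An \emph{ADE K3 surface} is a projective surface with at worst ADE singularities whose minimal resolution is a K3 surface. Fix $d\geq1$. ADE K3 surfaces with a primitive ample class of degree $2d$ form a separated Deligne--Mumford stack $\calF_{2d}$; see \cite[Section 2]{AE}.

Let $h$ be a primitive vector of square $2d$ in the K3 lattice and let $\bD$ be a component of the period domain of $h^\perp$. For $n\ge3$, let $\Gamma_n$ be the group of isometries of the K3 lattice which fix $h$, preserve $\bD$, and are trivial modulo $n$. Then $U_n=\Gamma_n\backslash\bD$ is a smooth variety of dimension $19$, and the Torelli theorem gives a finite surjective morphism $U_n\to\calF_{2d}$. We write $\calX_n\to U_n$ for the resulting family of ADE K3 surfaces and $\bV$ for the variation of Hodge structure with fibre $h^\perp$.

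By a \emph{toroidal compactification} $(B,D)$ of $U_n$ we always mean one which is a projective snc pair. We use the following standard facts.
\begin{enumerate}[(M1)]
\item Over a normal variety dominating $U_n$, a flat projective family of ADE K3 surfaces with the same generic fibre as the pull-back of $\calX_n$ is isomorphic to that pull-back. This holds because $\calF_{2d}$ is separated and the geometric generic fibre has Picard rank one.
\item The local monodromy of $\bV$ along $D$ is unipotent. If $\calH^{p,q}$ are the graded pieces of its canonical extension, the Gauss--Manin connection induces an isomorphism $T_B(-\log D)\cong\Hom(\calH^{2,0},\calH^{1,1})$ \cite{Mum,Har}.
\item Let $\Delta$ be a disc. A holomorphic map $(\Delta^*)^k\times\Delta^l\to U_n$ extends to a map into $B$ near the origin if and only if the logarithms of its $k$ monodromies lie in a common cone of the fan \cite[Section III.7]{AMRT}.
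\item For any projective alteration $\Sigma'\to\Sigma(B)$ there are a multiple $n'$ of $n$, a toroidal compactification $B_1$ of $U_{n'}$, and a toroidal morphism $B_1\to B$ such that $\Sigma(B_1)\to\Sigma(B)$ factors through $\Sigma'$. Indeed, there are finitely many cusps, so for $n'$ sufficiently divisible the translation lattices of $\Gamma_{n'}$ lie in any given multiple of those of $\Gamma_n$. One then refines the fan.
\end{enumerate}

\section{Kulikov models}\label{sec:kulikov}

\subsection{Background}

\begin{definition}\label{def:kulikov}
An \emph{ADE Kulikov model} over an snc pair $(B,D)$ is a flat projective morphism $f\colon\calX\to B$ with the following properties.
\begin{enumerate}[(K1)]
\item The fibres over $B\setminus D$ are ADE K3 surfaces.
\item $\omega_{\calX/B}$ is the pull-back of a line bundle on $B$.
\item Each closed point $x\in\calX$ is either an ADE singularity of its fibre or a semistable point.
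\end{enumerate}
Here $x$ is \emph{semistable} if $(\calX,f^*D)$ is an snc pair near $x$ and, in analytic coordinates for which $D$ is a union of coordinate hyperplanes, $f$ is given by $t_i=\prod_{j\in J_i}x_j$ for disjoint nonempty sets $J_i$.
\end{definition}

When there are no ADE points, this is a projective Kulikov model in the sense of \cite{Eng}. Near an ADE point the preimage of each component of $D$ is normal. So the components of $f^*D$ are Cartier everywhere, and they define a semistable map $\Sigma(\calX)\to\Sigma(B)$. Intersecting the strata of $(\calX,f^*D)$ with a fibre $X_b$ gives the \emph{strata of $X_b$}. These are its components, its double curves, and finitely many points which we call \emph{corners}.

\begin{lemma}\label{lem:pullback}
Let $\calX$ be an ADE Kulikov model over $(B,D)$ and let $(T,E)\to(B,D)$ be a morphism of snc pairs. Every projective subdivision of $\Sigma(\calX)\times_{\Sigma(B)}\Sigma(T)$ which is semistable over $\Sigma(T)$ defines an ADE Kulikov model over $(T,E)$, equal to $\calX\times_BT$ over $T\setminus E$. Such subdivisions always exist.
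\end{lemma}

\begin{proof}
Away from its ADE points $\calX\times_BT$ is toroidal, and its cones are cones of the fibre product. The cone at an ADE point maps isomorphically onto a cone of $\Sigma(T)$, so it is not subdivided. Hence the modification is an isomorphism near the ADE points and over $T\setminus E$, and is semistable elsewhere. Toroidal modifications preserve the relative log canonical bundle, which equals the relative dualising sheaf because the fibres are reduced. This gives (K2). Existence is Lemma \ref{lem:subdivide}.
\end{proof}

\subsection{Smooth models}

We first show that the ADE points cannot be left out of Definition \ref{def:kulikov}. Let $\calX\to S$ be a flat projective family of ADE K3 surfaces. A \emph{smooth model} of $\calX$ is a smooth proper analytic family of K3 surfaces over $S$ which is a fibrewise minimal resolution of $\calX$ over a dense Zariski open set. It is a \emph{simultaneous resolution} if this holds over all of $S$.

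\begin{theorem}\label{thm:nosmooth}
Let $\calX\to S$ be either a very general net of quartic surfaces, or the family $\calX_n\to U_n$ for any $d$ and $n$. Then there is no alteration $S'\to S$ over which the pull-back of $\calX$ has a smooth model.
\end{theorem}

A Kulikov model over a disc with trivial monodromy is smooth. So the theorem also rules out everywhere semistable, relatively $K$-trivial models over any alteration.

\begin{lemma}\label{lem:chamber}
If $S$ is smooth and $\calX\to S$ has a smooth model, then it has a simultaneous resolution.
\end{lemma}

\begin{proof}
We use the description of the fine moduli space of marked K3 surfaces \cite[Expos\'e XIII]{BBD}: a marked family is the same thing as a holomorphic period map together with a continuous choice of Weyl chamber, which serves as the K\"ahler cone.

A relatively ample class $L$ on $\calX$ extends to a flat $(1,1)$-class on the smooth model. Near $s_0\in S$, choose continuously varying K\"ahler classes $\kappa(s)$ on this model. The root hyperplanes are locally finite in the space of positive $3$-planes. So for $s$ near $s_0$ and small $\epsilon>0$, a root of type $(1,1)$ orthogonal to $L+\epsilon\kappa(s)$ would be orthogonal to $L$, and hence to $\kappa(s)$, which is impossible. Thus $L+\epsilon\kappa(s)$ defines a continuous choice of chamber. By convexity it does not depend on $\epsilon$ or $\kappa$.

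The corresponding local families glue, since an automorphism of a K3 surface is determined by its action on cohomology. We get a smooth model on which $L$ is nef in every fibre. Its relative ample model agrees with $\calX$ generically, and hence everywhere by separatedness.
\end{proof}

The obstruction is an inequality of Chern numbers. A flat projective family $f$ of ADE K3 surfaces is a local complete intersection morphism, so it has a virtual tangent bundle $T_f$, compatible with base change. Put $\lambda=c_1(f_*\omega_f)$.

\begin{proposition}\label{prop:inequality}
Let $f\colon\calX\to S$ be a flat projective family of ADE K3 surfaces over a smooth projective surface, with smooth generic fibre. Suppose that $\lambda\ne0$ and that the rational Picard group of a very general fibre is spanned by line bundles on $\calX$. If $f$ has a simultaneous resolution, then
\[ \int_{\calX}c_2(T_f)^2\le 88\int_S\lambda^2. \]
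\end{proposition}

\begin{proof}
Let $\rho\colon\widetilde\calX\to\calX$ be the resolution and put $g=f\rho$. Then $\widetilde\calX$ is a compact Moishezon fourfold. Write $c_i=c_i(T_g)$, so that $c_1=-g^*\lambda$ and $g_*c_2=24$. Riemann--Roch for $g$ and the structure sheaf gives
\[ \tfrac12\lambda^2=\tfrac1{720}\,g_*(-c_1^4+4c_1^2c_2+3c_2^2), \]
so $g_*c_2^2=88\lambda^2$, as in \cite{GK}.

Consider the class $z=c_2(T_g)-\rho^*c_2(T_f)$. It vanishes on the complement of the exceptional locus of $\rho$. This locus has dimension at most $2$, and its image has dimension at most $1$. So $\rho$ is small, and $z$ is a combination of classes of surfaces contracted by $\rho$. In particular $z$ has type $(2,2)$ and is orthogonal to $\rho^*H^4(\calX,\bQ)$. Therefore
\[ z^2=88\int_S\lambda^2-\int_\calX c_2(T_f)^2. \]

By the theorem of the fixed part, $H^0(S,R^2g_*\bQ)$ is a constant sub-Hodge structure of the cohomology of the fibres. It has no $(2,0)$-part because $\lambda\ne0$, so it lies in the rational Picard group of a very general fibre. The Leray spectral sequence now gives $H^2(\widetilde\calX,\bQ)=\rho^*H^2(\calX,\bQ)$. If $\eta$ is ample on $\calX$, then $z\cdot\rho^*\eta$ is orthogonal to this group, so $z\cdot\rho^*\eta=0$.

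As $\rho$ is small, $H^*(\widetilde\calX,\bQ)$ is the intersection cohomology of the projective variety $\calX$, compatibly with Hodge structures and intersection pairings. The Hodge--Riemann relations for intersection cohomology \cite[Section 2.2]{dCM} say that the pairing is positive definite on real $\eta$-primitive classes of type $(2,2)$. Hence $z^2\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nosmooth}]
We may assume that $S'$ is smooth, and projective when it is a surface. Both sides of the inequality above are multiplied by the degree under an alteration. Let $\ell$ be the class of a line in $\bP^2$.

A very general net of quartics is a divisor of class $4H+\ell$ in $\bP^3\times\bP^2$. Its members are ADE K3 surfaces, a very general one has Picard rank one, and $\lambda=\ell$. From $c(T_f)=(1+H)^4/(1+4H+\ell)$ we obtain
\[ c_2(T_f)=6H^2+4H\ell+\ell^2,\qquad \int_\calX c_2(T_f)^2=48+4\cdot28=160>88. \]
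Lemma \ref{lem:chamber} and Proposition \ref{prop:inequality} give the first case.

For the second case we use a net of elliptic surfaces. Let $p$ be the class of a point in $\bP^1$ and put $m=2p+\ell$ on $\bP^1\times\bP^2$. Consider the Weierstrass family $y^2=x^3+ax+b$, where $a$ and $b$ are very general sections of $\calO(4m)$ and $\calO(6m)$. Among pairs of binary forms of degrees $8$ and $12$, those which are non-minimal or have identically vanishing discriminant have codimension greater than $2$. So every fibre over $\bP^2$ is an ADE K3 surface. The Picard group of a very general fibre is spanned by $p$ and the zero section $\sigma$, and $\lambda=\ell$. We have $\sigma^2=-\sigma m$ and
\[ c(T_f)=(1+2p)\,\frac{(1+3\sigma)(1+3\sigma+2m)(1+3\sigma+3m)}{1+9\sigma+6m}. \]
Thus $c_2(T_f)=12\sigma m+12m^2-2pm$, and
\[ \int c_2(T_f)^2=\int_{\bP^1\times\bP^2}(144m^3-48pm^2)=816>88. \]
So this net has no smooth model over any alteration.

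The class $\sigma+(d+1)p$ is primitive and nef of degree $2d$ on each fibre, and its ample model defines a morphism $\bP^2\to\calF_{2d}$. Suppose that $\calX_n$ has a smooth model over $S'$. By Lemma \ref{lem:chamber} it has a simultaneous resolution there. Since $S'\to\calF_{2d}$ is proper and surjective, some alteration of $\bP^2$ lifts to $S'$. Pulling back the resolution gives a smooth model of the Weierstrass net, which is a contradiction.
\end{proof}

\subsection{Minimal model approach}

Over a curve, Kulikov models can be obtained from the minimal model program; see \cite{Kaw,Mau} and \cite[Appendix A]{Oda}. To extend this we cut out each fibre by adding divisors to the boundary, a device also used in \cite{HMX}. A \emph{completion} of $D$ at a closed point $b\in B$ is an snc divisor $\Theta\supset D$, defined near $b$, with $\dim B$ components through $b$. Statements about $\Theta$ are understood to hold over a neighbourhood of $b$.

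\begin{proposition}\label{prop:criterion}
Let $(B,D)$ be an snc pair and let $f\colon\calX\to B$ be a projective morphism from a normal variety, whose generic fibre is a smooth K3 surface. Then $f$ is an ADE Kulikov model if and only if
\begin{enumerate}[(a)]
\item $K_\calX$ and the components of $f^*D$ are $\bQ$-Cartier, and $K_\calX$ is $f$-nef;
\item $f^*H$ is a prime divisor for each prime divisor $H\not\subset D$;
\item $(\calX,f^*\Theta)$ is dlt for each $b\in B$ and each completion $\Theta$ at $b$.
\end{enumerate}
In this case $\calX$ is terminal, and the lc centres of $(\calX,f^*\Theta)$ contained in $X_b$ are the strata of $X_b$.
\end{proposition}

\begin{proof}
Let $f$ be an ADE Kulikov model. Conditions (a) and (b) are clear, and $(\calX,f^*\Theta)$ is snc at semistable points. Near an ADE point of $X_b$, choose a Cartier divisor $A$ which contains the non-smooth locus of $f$ but not $X_b$. Then $(X_b,\epsilon A|_{X_b})$ is klt for small $\epsilon$. By repeated inversion of adjunction \cite{Kwk}, $(\calX,f^*\Theta+\epsilon A)$ is lc. So no lc centre of $(\calX,f^*\Theta)$ lies in the non-smooth locus near this point. This proves (c) and the description of the lc centres.

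Now let $F$ be a divisor over $\calX$ whose centre lies in the singular locus. We may choose $b$ and $\Theta$ so that $f^*\Theta$ contains the centre. The discrepancies satisfy $a(F,\calX)\geq a(F,\calX,f^*\Theta)+1>0$, so $\calX$ is terminal.

Conversely, assume (a)--(c) and put $r=\dim B$. In a dlt pair, an intersection of $m$ distinct components of the reduced boundary has pure codimension $m$, and its components are normal lc centres \cite[Theorem 4.16]{Kol}. So every fibre has dimension $2$. As $\calX$ is Cohen--Macaulay, $f$ is flat.

The divisor $K_\calX$ is linearly equivalent to a vertical integral divisor. This divisor is $f$-nef, so by Zariski's lemma it is a rational multiple of $f^*H$ over the generic point of each prime divisor $H$. The multiple is an integer because $f^*H$ is reduced. Since $f$ is equidimensional, $K_\calX$ is the pull-back of a Cartier divisor. This proves (K2).

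Let $x\in X_b$, let $V_1,\dots,V_m$ be the components of $f^*\Theta$ through $x$, and let $W$ be the germ of their intersection. We have $r\le m\le r+2$.
\begin{itemize}
\item If $m=r$, then $W=X_b$ near $x$. By adjunction it is klt and Gorenstein, so $x$ is a smooth point or an ADE singularity of $X_b$.
\item If $m=r+2$, then $x$ is an lc centre, so the pair is snc at $x$.
\item If $m=r+1$, then $W$ is a curve. The $V_j$ generate a finite subgroup of the local class group. Let $(\widetilde\calX,\tilde x)\to(\calX,x)$ be the associated abelian cover, with group $G$ fixing $\tilde x$. It is \'etale over the smooth locus, so the pulled back pair is dlt, and the preimages of the $V_j$ are Cartier. Their intersection is Cohen--Macaulay and generically reduced. It is the minimal lc centre through $\tilde x$, so it is a smooth curve. Hence $\widetilde\calX$ is smooth, with coordinates $x_1,\dots,x_m,z$ consisting of $G$-eigenfunctions, where $x_j$ defines the preimage of $V_j$. Since $K_\calX+f^*\Theta$ is Cartier, the form $d\log x_1\wedge\dots\wedge d\log x_m\wedge dz$ is invariant. So $z$ is invariant, and $G$ fixes the preimage of $W$ pointwise. But the cover is \'etale over the generic point of $W$. Thus $G$ is trivial and the pair is snc at $x$.
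\end{itemize}
At an snc point, each equation of a component of $\Theta$ pulls back to a unit times a product of coordinates, and these products have no common factor. This proves (K3). If $b\notin D$, then (b) forces $m=r$ everywhere on $X_b$. So $X_b$ has ADE singularities, trivial canonical bundle, and $\chi(\calO)=2$, which proves (K1).
\end{proof}

\begin{proposition}\label{prop:alteration}
Let $(B,D)$ be a toroidal compactification of $U_n$. There are a projective snc pair $(B',D')$, an alteration $\pi\colon(B',D')\to(B,D)$, and an ADE Kulikov model $\calY\to B'$ which equals $\pi^*\calX_n$ over $B'\setminus D'$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:ssr}(2) to a compactification of $\calX_n$ to get $\calW\to B'$. This satisfies (b) and (c) of Proposition \ref{prop:criterion}. Its general fibre has a good minimal model, so by \cite[Theorem 2.12 and Corollary 2.9]{HX} the $K_\calW$-minimal model program over $B'$ with scaling terminates, with a $\bQ$-factorial output $\calY$.

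Each $f^*\Theta$ is numerically trivial over the base. So every step is also $(K+f^*\Theta)$-negative, and preserves (c). Condition (b) is preserved because no divisors are extracted. Hence $\calY$ is an ADE Kulikov model. After blowing up $B'$, enlarging $D'$, and applying Lemma \ref{lem:pullback}, we may assume that $\pi^{-1}(D)\subset D'$. The last assertion is (M1).
\end{proof}

The next result will let us compare different models. It says that a crepant modification which is an isomorphism at the generic points of the strata preserves the conditions above in every fibre, however special.

\begin{proposition}\label{prop:flop}
Let $\calX$ be an ADE Kulikov model over $(B,D)$ with smooth generic fibre. Let $\calX\xrightarrow{g}\overline\calX\leftarrow\calX^+$ be birational morphisms of normal varieties, projective over $B$. Suppose that $g$ is an isomorphism at the generic point of each stratum, and that the second morphism is small.

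Then $(\calX^+,f^*D)$ is dlt, and $\calX\dashrightarrow\calX^+$ is an isomorphism at the generic points of all strata of both pairs. If the components of $f^*D$ on $\calX^+$ are $\bQ$-Cartier, then $\calX^+$ is an ADE Kulikov model.
\end{proposition}

\begin{proof}
Let $A$ be the pull-back of a relatively ample divisor on $\overline\calX$. Let $S$ be a stratum of a fibre $X_b$, of dimension $e\geq1$. It is a connected component of a fibre of some stratum $\calS$ of $\calX$, which dominates the open stratum of $B$ containing $b$. Over this open stratum $\calS$ is flat with normal fibres, so its Stein factorisation is \'etale. Thus $A^e\cdot S$ can be computed on the generic fibre. It is positive, because $g$ is birational on $\calS$.

It follows that $g$ contracts only finitely many curves in $X_b$, and that none of them is a double curve. Suppose that a contracted curve $C$ passes through a corner. Let $V$ be the minimal resolution of a component of $X_b$ containing $C$, and let $D_V\sim-K_V$ be its double locus. Two branches of $D_V$ pass through the corner, so $K_V\cdot C\le-2$. Also $C^2<0$, by the Hodge index theorem. This contradicts adjunction. By Zariski's main theorem, $g$ is therefore an isomorphism at the generic point of every stratum of $X_b$.

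Let $\Theta$ be a completion at $b$. After shrinking $B$, every lc centre of $(\calX,f^*\Theta)$ contains a stratum of $X_b$, so $g$ is an isomorphism at its generic point. The small morphism $\calX^+\to\overline\calX$ is an isomorphism over the smooth locus. On both $\calX$ and $\calX^+$ the divisor $K+f^*\Theta$ is the pull-back of the same divisor on $B$, so the two pairs have the same discrepancies. Hence $(\calX^+,f^*\Theta)$ is dlt, and its lc centres are the transforms of those of $(\calX,f^*\Theta)$. The same holds with $D$ in place of $\Theta$. Proposition \ref{prop:criterion} gives the final claim.
\end{proof}

\subsection{Deformation approach}

The alteration $\pi$ in Proposition \ref{prop:alteration} may be badly ramified. We now enlarge $\calY$, near any point of $B'$, to a family whose periods move freely. The argument follows the logarithmic smoothing theory of Kawamata and Namikawa \cite{KN}; compare \cite{Ols,Eng}.

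Fix $b'\in B'$ and let $t_1,\dots,t_k$ be equations for the components of $D'$ through $b'$. Choose \'etale coordinates $x=(x_1,\dots,x_{19})$ at $\pi(b')$, such that each $x_a$ either defines a component of $D$ or is a unit, and all components of $D$ through $\pi(b')$ occur. The forms $d\log x_a$ are then a local basis of $\Omega^1_B(\log D)$. We use multi-index notation for monomial maps.

\begin{proposition}\label{prop:versal}
There exist a pointed variety $(Z,o)$ with a smooth morphism $t\colon Z\to\bA^k$, an ADE Kulikov model $\calY_Z$ over $(Z,\{t_1\cdots t_k=0\})$, a morphism of pairs $P\colon Z\to B$, and a holomorphic germ $\iota\colon(B',b')\to(Z,o)$, with the following properties.
\begin{enumerate}[(1)]
\item $t\circ\iota=t$ and $P\circ\iota=\pi$.
\item $\calY_Z\cong P^*\calX_n$ over $Z^\circ=\{t_1\cdots t_k\neq0\}$.
\item $x\circ P=t^\mu e$, where $\mu$ is a matrix of non-negative integers and $e\colon Z\to\bG_m^{19}$ is a morphism such that $(t,e)\colon Z\to\bA^k\times\bG_m^{19}$ is smooth.
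\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be the fibre of $\calY$ over $b'$ and let $\calL$ be relatively ample on $\calY$.

\emph{Step 1: resolving the ADE points.} The versal deformation space of an ADE point of $S$ is $\mathfrak h/W$, for the corresponding Cartan algebra and Weyl group. Near $b'$, the monodromy of the smooth fibres acts on the vanishing root lattice through $W$. This lattice embeds in $\pi^*\bV$, so the action is also unipotent by (M2). It is therefore trivial. As $B'$ is normal, the classifying map lifts to $\mathfrak h$. By Brieskorn's theorem (see \cite{Art}) the ADE points have a simultaneous resolution $\widetilde\calY$ near $b'$. This family is semistable everywhere. Denote its central fibre by $\widetilde S$.

\emph{Step 2: Hodge numbers.} Let $\Omega^p$ denote the sheaves of relative logarithmic forms. Restrict $\widetilde\calY$ to a general disc through $b'$, and use Lemma \ref{lem:subdivide} to modify it to a semistable family. The components of the new central fibre are projective, so the sheaves $R^qf_*\Omega^p$ are locally free by Steenbrink's theorem \cite[Section 11.2]{PS}. The toroidal modification does not change these sheaves. By cohomology and base change, $h^q(\widetilde S,\Omega^p)$ is the Hodge number $h^{p,q}$ of a K3 surface.

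\emph{Step 3: the versal family.} Let $V_j$, for $j\in J_i$, be the components of $\{t_i=0\}$ in $\calY$. They give line bundles with sections $(\calO(V_j),s_j)$, and trivialisations of $\bigotimes_{j\in J_i}\calO(V_j)$ taking $\prod_{j\in J_i} s_j$ to $t_i$. Flat projective polarised families with such data form an algebraic stack, locally of finite type over $\bA^k$. Let $Z_0$ be a smooth chart at the point defined by $S$. The data encode the logarithmic structure \cite{Kat}. After shrinking $Z_0$, the family over it is logarithmically smooth apart from ADE points, since this is true of $S$.

By Artin's theorem \cite{Art}, simultaneous resolutions of these ADE points are represented by an algebraic space over $Z_0$. Let $(Z,o)$ be an \'etale chart of it at the point defined by $\widetilde S$. It carries a projective family $\calY_Z$ with a resolution $\widetilde\calY_Z$, and Step 1 provides $\iota$. Deformations of $\widetilde S$ blow down to deformations of $S$ \cite{Wah}, and line bundles trivial on the exceptional curves descend. So $Z$ is formally versal for logarithmically smooth deformations of $(\widetilde S,\calL)$ over $\bA^k$.

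Let $\calT$ be the logarithmic tangent bundle of $\widetilde S$. The obstructions to such deformations lie in $H^2(\calE)$, where $0\to\calO\to\calE\to\calT\to0$ is the Atiyah extension of $\calL$. Since $\Omega^2$ is trivial we have $\calT\cong\Omega^1$, so $H^2(\calT)=0$ by Step 2. The connecting map $H^1(\calT)\to H^2(\calO)$ is cup product with $c_1(\calL)\in H^1(\Omega^1)$. This class has nonzero square, so the map is surjective by Serre duality. Thus $H^2(\calE)=0$.

It follows that $t\colon Z\to\bA^k$ is smooth at $o$, and that the Kodaira--Spencer map
\begin{equation}\label{eq:KS}
T_o(Z/\bA^k)\longrightarrow\ker\big(H^1(\calT)\to H^2(\calO)\big)
\end{equation}
is surjective. As $H^1(S,\calO)=0$, the dualising sheaf remains trivial on nearby fibres. After shrinking $Z$, the family $\calY_Z$ is an ADE Kulikov model.

\emph{Step 4: the period map.} The germ $\iota$ identifies the local fundamental groups of the complements of the two boundaries. So the level structure extends from $\widetilde\calY$ to $\widetilde\calY_Z$, over the intersection of $Z^\circ$ with a polydisc around $o$. We get a period map $P$ to $U_n$ with $P\circ\iota=\pi$, and the Torelli theorem gives (2). The maps $P$ and $\pi$ have the same monodromies, so by (M3) $P$ extends to a map into $B$. Over $Z^\circ$ it is a local analytic section of the finite morphism $Z^\circ\times_{\calF_{2d}}U_n\to Z^\circ$. Hence $P$ and the isomorphism in (2) become algebraic on an \'etale neighbourhood of $o$. Each $x_a\circ P$ is invertible on $Z^\circ$ near $o$, so $x\circ P=t^\mu e$ for a tuple of units $e$.

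\emph{Step 5: its derivative.} By Step 2 and semicontinuity, the sheaves $R^qf_*\Omega^p$ of $\widetilde\calY_Z$ are locally free near $o$ and commute with base change. The Hodge spectral sequence degenerates generically, hence everywhere. The Gauss--Manin connection has nilpotent residues, because the family is semistable. So the primitive logarithmic de Rham cohomology, with its Hodge filtration, is the pull-back under $P$ of the canonical extension of $\bV$.

Under (M2), the logarithmic derivative of $P$ is therefore cup product with the Kodaira--Spencer class: this holds on $Z^\circ$, and both are maps of vector bundles. The target of \eqref{eq:KS} is identified with $\Hom(\calH^{2,0},\calH^{1,1})$ at $P(o)$. So $T_o(Z/\bA^k)$ surjects onto the fibre of $T_B(-\log D)$. On $T_o(Z/\bA^k)$ we have $P^*d\log x_a=d\log e_a$, which proves (3).
\end{proof}

\section{Construction}\label{sec:construction}

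We can now state and prove the main theorem.

\begin{theorem}\label{thm:main}
For every $d\ge1$ there are a level $n$ and a smooth projective toroidal compactification $(B,D)$ of $U_n$, such that the universal family $\calX_n\to U_n$ extends to an ADE Kulikov model over $(B,D)$.
\end{theorem}

By Lemma \ref{lem:pullback}, the conclusion then holds for every multiple of $n$ and every toroidal compactification whose fan refines that of $B$. The proof occupies the next three subsections.

\subsection{Local models}

\begin{proposition}\label{prop:local}
For some level $n$ and some toroidal compactification of $U_n$, the family $\calX_n$ extends to an ADE Kulikov model over an \'etale neighbourhood of each point.
\end{proposition}

\begin{proof}
Start with any $(B,D)$ and let $\pi\colon B'\to B$ be as in Proposition \ref{prop:alteration}. It induces a map $\mu\colon\Sigma(B')\to\Sigma(B)$. Choose a projective alteration $\Sigma'$ of $\Sigma(B)$ such that, for every cone $\sigma'$ of $\Sigma(B')$,
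\begin{itemize}
\item $\mu(\sigma')$ is a union of cones of $\Sigma'$, and
\item each integral point of $\Sigma'$ in $\mu(\sigma')$ is the image of an integral point of $\sigma'$.
\end{itemize}
The first condition is achieved by (C), and the second by scaling all lattices by a sufficiently divisible integer. Let $g\colon B_1\to B$ be given by (M4). We show that $B_1$ has the required property.

Let $b\in B_1$, with cone $\sigma$ and boundary coordinates $q=(q_1,\dots,q_l)$. Choose a holomorphic disc $\gamma\colon\Delta\to B_1$ with $\gamma(0)=b$, such that $g\gamma(\Delta^*)$ avoids $\pi(D')$. After a ramified cover of the disc, $g\gamma$ lifts to $\gamma'\colon\Delta\to B'$. Put $b'=\gamma'(0)$, let $\sigma'$ be its cone, and apply Proposition \ref{prop:versal} at $b'$. By part (1) of that proposition, its matrix $\mu$ represents our map $\mu$ on $\sigma'$. Write $x\circ g=q^\nu u$, where $u$ is a tuple of units.

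The orders of vanishing of $q\circ\gamma$ give an interior point of $\sigma$ whose image lies in $\mu(\sigma')$. By the first condition on $\Sigma'$, the whole image of $\sigma$ lies in $\mu(\sigma')$. By the second, we can lift the generators of $\sigma$ to integral points of $\sigma'$. This gives a matrix $s$ of non-negative integers with $\mu s=\nu$.

For small $\tau\neq0$, put $c=t(\gamma'(\tau))\,q(\gamma(\tau))^{-s}\in\bG_m^k$. Near $b$, define
\[ \varphi_\tau=(c\,q^s,\ c^{-\mu}u)\colon B_1\longrightarrow\bA^k\times\bG_m^{19}. \]
We claim that $\varphi_\tau(b)$ tends to $(0,e(o))$ as $\tau\to0$. Its $i$th coordinate in $\bA^k$ is $0$ if the $i$th row of $s$ is nonzero, and is $t_i(\gamma'(\tau))$ otherwise. For the other coordinates, the equality $g\gamma=P\iota\gamma'$ gives
\[ c^{-\mu}=e(\iota\gamma'(\tau))\,/\,u(\gamma(\tau)), \]
and the claim follows.

The morphism $(t,e)$ is smooth, and hence open. So for small $\tau$ the map $\varphi_\tau$ lifts to $\psi\colon T\to Z$ on an \'etale neighbourhood $T$ of $b$, with $\psi(b)$ as close to $o$ as we wish. Then
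\[ x\circ P\circ\psi=(c\,q^s)^\mu\,c^{-\mu}u=x\circ g. \]
As $x$ is injective on an analytic neighbourhood of $P(o)=g(b)$, we have $P\circ\psi=g$. Now apply Lemma \ref{lem:pullback} to $\calY_Z$ and $\psi$.
\end{proof}

\subsection{A common cone complex}

Local models need not agree on overlaps. We next arrange that they agree at the generic points of their strata. Given \'etale maps $T_\alpha\to B$ and a variety $\calW$ over $B$, we write $\calW_\alpha=\calW\times_BT_\alpha$.

\begin{proposition}\label{prop:common}
For some $n$ there exist a toroidal compactification $(B,D)$ of $U_n$, finitely many \'etale maps $T_\alpha\to B$ covering $B$, ADE Kulikov models $\calX_\alpha\to T_\alpha$ extending $\calX_n$, and a smooth quasi-projective variety $\calW\to B$ birational to $\calX_n$, with the following properties.
\begin{enumerate}[(1)]
\item $(\calW,f^*D)$ is an snc pair.
\item The canonical bundles of $\calW$ and of the $\calX_\alpha$ are pull-backs of a single line bundle on $B$, compatibly with the birational maps $\calW_\alpha\dashrightarrow\calX_\alpha$.
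\item Each map $\calW_\alpha\dashrightarrow\calX_\alpha$ is an isomorphism at the generic points of all strata of both sides.
\end{enumerate}
\end{proposition}

\begin{proof}
Begin with $B$, $T_\alpha$, and $\calX_\alpha$ from Proposition \ref{prop:local}.

\emph{Step 1: a global home for the lc places.} Let $\calW'\to B$ be a smooth projective birational model of $\calX_n$ on which the reduced preimage $D_{\calW}$ of $D$ is snc. Put $\calN=f_*\omega_{\calW'}(D_\calW)$. Both $(\calW'_\alpha,D_\calW)$ and $(\calX_\alpha,f^*D)$ are lc with Cartier log canonical divisor, and are canonical away from the boundary. Comparing them on a common resolution gives
\[ \calN|_{T_\alpha}=f_*\omega_{\calX_\alpha}(f^*D), \]
so $\calN$ is a line bundle. Let $E$ be the divisor of zeros of $f^*\calN\to\omega_{\calW'}(D_\calW)$. Then $(\calW'_\alpha,D_\calW-E)$ is crepant birational to $(\calX_\alpha,f^*D)$. Its lc places are those lc places of $(\calW'_\alpha,D_\calW)$ whose centres are not contained in $E$.

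Set $\calW^0=\calW'\setminus\Supp E$, with the boundary induced by $D_\calW$. We have shown that $\Sigma(\calW^0_\alpha)$ and $\Sigma(\calX_\alpha)$ have the same integral points, viewed as sets of valuations. Note also that $\Sigma(\calW^0_\alpha)\to\Sigma(\calW^0)$ is an isomorphism on each cone.

\emph{Step 2: domination.} Choose an ideal sheaf $\mathfrak a_\alpha$ on $\calW^0_\alpha$ whose blow-up resolves the map to $\calX_\alpha$. On each cone, the function $v\mapsto v(\mathfrak a_\alpha)$ is the minimum of finitely many integral linear functions, read off from the Newton polyhedron of $\mathfrak a_\alpha$ at the generic point of the stratum. By (C), there is a regular projective subdivision of $\Sigma(\calW^0)$ which makes all these functions linear on cones. Let $\calW^1\to\calW^0$ be the corresponding modification.

At the generic point of a stratum of $\calW^1_\alpha$, the Newton polyhedron of $\mathfrak a_\alpha$ now has one vertex. So the ideal is principal, and $\calW^1_\alpha\dashrightarrow\calX_\alpha$ is a morphism there. Equations of boundary components pull back to monomials times units, so each cone of $\Sigma(\calW^1_\alpha)$ maps linearly into a cone of $\Sigma(\calX_\alpha)$. This map is bijective on integral points by Step 1. It is therefore a subdivision.

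\emph{Step 3: projectivity.} Using (C), choose a projective subdivision $\Sigma_\alpha$ of $\Sigma(\calX_\alpha)$ which refines $\Sigma(\calW^1_\alpha)$. Using (C) again, choose a regular projective subdivision $\Sigma^2$ of $\Sigma(\calW^1)$ whose pull-back $\Sigma^2_\alpha$ refines $\Sigma_\alpha$ for every $\alpha$. The convex function defining $\Sigma^2$ shows, by restriction, that $\Sigma^2_\alpha$ is projective over $\Sigma_\alpha$. Hence it is projective over $\Sigma(\calX_\alpha)$.

\emph{Step 4: semistability.} Apply Theorem \ref{thm:ssr}(1) to $\Sigma^2\to\Sigma(B)$, followed by (M4) and Lemma \ref{lem:subdivide}. We obtain a toroidal compactification $B_2\to B$ of higher level, and a projective subdivision $\Sigma^3$ of $\Sigma^2\times_{\Sigma(B)}\Sigma(B_2)$ which is semistable over $\Sigma(B_2)$.

Let $\calW$ be the toroidal modification of the normalised base change of $\calW^1$ defined by $\Sigma^3$. It satisfies (1). By Step 3 and Lemma \ref{lem:pullback}, the pull-back of $\Sigma^3$ also defines an ADE Kulikov model $\calX'_\alpha$ over $T_\alpha\times_BB_2$. All these operations are logarithmically \'etale. So the log canonical bundles are still pulled back from $\calN$, which gives (2), and $\calW_\alpha$ and $\calX_\alpha'$ still have the same lc places.

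Let $\xi$ be the generic point of a stratum of $\calW_\alpha$. The map to $\calX_\alpha\times_BB_2$ is defined at $\xi$, by Step 2. It takes the cone of $\xi$ isomorphically onto a cone of the subdivision defining $\calX'_\alpha$. So it lifts to $\calX'_\alpha$, and boundary coordinates pull back to boundary coordinates. The image of $\xi$ is the centre of an lc place, and is thus the generic point of a stratum of the same codimension. The lift is birational and quasi-finite at $\xi$, so it is an isomorphism there by Zariski's main theorem. Every stratum of $\calX'_\alpha$ is the centre of an lc place, so arises in this way. This proves (3), with $B_2$ and $\calX_\alpha'$ in place of $B$ and $\calX_\alpha$.
\end{proof}

\subsection{The global model}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the data of Proposition \ref{prop:common}. We may assume that each $T_\alpha$ is affine and irreducible. Embed $\calW$ as an open subset of a smooth variety $\overline\calW$, projective over $B$. The $\calX_\alpha$ are terminal, so property (2) gives
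\[ K_{\overline\calW}\sim f^*G+E, \]
where $G$ is a divisor on $B$ and $E$ is effective and disjoint from $\calW$.

Run the $K_{\overline\calW}$-minimal model program over $B$ with scaling. As in Proposition \ref{prop:alteration}, it ends with a projective, $\bQ$-factorial, terminal model $\calY\to B$. Each step contracts only curves in the transform of $E$, so $\calW$ is an open subset of $\calY$. We show that $\calY$ is an ADE Kulikov model.

Both $\calY_\alpha$ and $\calX_\alpha$ are terminal with relatively nef canonical divisor, so they are isomorphic in codimension one \cite[Corollary 3.54]{KM}. By property (3), the map $\calX_\alpha\dashrightarrow\calY_\alpha$ is also an isomorphism at the generic point of each stratum of $\calX_\alpha$.

Let $\calX^0\to\calX_\alpha$ be a small projective $\bQ$-factorialisation. It is an ADE Kulikov model by Proposition \ref{prop:flop}, applied with $g$ the identity. Let $R$ be the transform on $\calX^0$ of a general very ample divisor on $\calY_\alpha$. Then $R$ is big and movable, and contains no stratum. For small $\epsilon>0$, the $(K+\epsilon R)$-minimal model program over $T_\alpha$ with scaling terminates \cite{BCHM}. It gives a sequence of flops, followed by the morphism to the ample model of $R$:
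\[ \calX^0\dashrightarrow\calX^1\dashrightarrow\dots\dashrightarrow\calX^m\longrightarrow\calY_\alpha. \]
Suppose that $\calX^i$ is an ADE Kulikov model on which the transform of $R$ contains no stratum. The next flopping locus lies in this transform, so Proposition \ref{prop:flop} applies and $\calX^{i+1}$ has the same two properties. By induction $\calX^m$ is an ADE Kulikov model, and $\calX^m\to\calY_\alpha$ is an isomorphism at the generic points of its strata.

Apply Proposition \ref{prop:flop} once more, to this last morphism. It shows that $(\calY_\alpha,f^*D)$ is dlt, and that the generic points of all its strata lie in $\calW_\alpha$. Let $V$ be a component of $f^*D$ on $\calY$. If two components of $V_\alpha$ met, they would meet along a stratum, and hence inside $\calW_\alpha$. This is impossible, because $V\cap\calW$ is smooth. So $V$ is normal and, as $\calY$ is $\bQ$-factorial, each component of $V_\alpha$ is $\bQ$-Cartier. Thus $\calY_\alpha$ is an ADE Kulikov model.

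The $T_\alpha$ cover $B$ and the components of $f^*D$ are normal, so $\calY\to B$ is an ADE Kulikov model. Its restriction to $U_n$ is $\calX_n$, by (M1).
\end{proof}

\subsection{Other families}

\begin{corollary}\label{cor:main}
\begin{enumerate}[(1)]
\item Let $\calX\to V$ be a smooth projective family of K3 surfaces over a smooth quasi-projective variety of any dimension. There is a finite \'etale cover $V'\to V$ such that $\calX\times_VV'$ extends to an ADE Kulikov model over a projective snc compactification of $V'$.
\item Let $L$ be a primitive hyperbolic sublattice of the K3 lattice containing $h$. Let $U_{L,n}$ be the quotient of its period domain $\bD_L\subset\bD$ by the subgroup of $\Gamma_n$ fixing $L$. For $n$ sufficiently divisible, the family of ADE K3 surfaces over $U_{L,n}$ on which $h$ is ample extends to an ADE Kulikov model over a toroidal compactification of $U_{L,n}$.
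\end{enumerate}
\end{corollary}

\begin{proof}
In (1), choose a primitive polarisation and let $2d$ be its degree. Take $n$ and $B$ from Theorem \ref{thm:main}. A finite \'etale cover $V'$ carries a level structure, so the family over it is the pull-back of $\calX_n$ under a morphism $V'\to U_n$. Choose an snc compactification of $V'$ which maps to $B$, and apply Lemma \ref{lem:pullback}.

In (2), the family is the pull-back of $\calX_n$ under $U_{L,n}\to U_n$. This map extends to toroidal compactifications when the fan on the source is sufficiently fine \cite{Har}, and Lemma \ref{lem:pullback} applies again.
\end{proof}

\begin{remark}
For $L=H\oplus E_8\oplus E_8$, part (2) gives one projective family over a compactification of the moduli space studied in \cite{DPT}, with level structure, including both its Type II and its Type III boundary. The family in Theorem \ref{thm:main} is not canonical, as the flops in \cite{DPT} lead one to expect. It depends on the subdivisions and on the choice of minimal model, and the proof gives no explicit level or fan.
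\end{remark}

\begin{thebibliography}{AMRT10}

\bibitem[AK00]{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem[ALT18]{ALT} K. Adiprasito, G. Liu, and M. Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[ABE22]{ABE} V. Alexeev, A. Brunyate, and P. Engel, \emph{Compactifications of moduli of elliptic K3 surfaces: stable pair and toroidal}, Geom. Topol. \textbf{26} (2022).

\bibitem[AE23]{AE} V. Alexeev and P. Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. \textbf{198} (2023).

\bibitem[AET23]{AET} V. Alexeev, P. Engel, and A. Thompson, \emph{Stable pair compactification of moduli of K3 surfaces of degree 2}, J. Reine Angew. Math. \textbf{799} (2023).

\bibitem[Art74]{Art} M. Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974).

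\bibitem[AMRT10]{AMRT} A. Ash, D. Mumford, M. Rapoport, and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[BBD85]{BBD} A. Beauville, J.-P. Bourguignon, and M. Demazure (eds.), \emph{G\'eom\'etrie des surfaces K3: modules et p\'eriodes}, Ast\'erisque \textbf{126} (1985).

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[dCM05]{dCM} M. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[DPT23]{DPT} C. Doran, J. Prebble, and A. Thompson, \emph{Normal forms and Tyurin degenerations of K3 surfaces polarised by a rank 18 lattice}, arXiv:2311.10394.

\bibitem[Eng26]{Eng} P. Engel, \emph{Polync varieties and multiparameter Kulikov models}, arXiv:2601.21871.

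\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fri84]{Fri} R. Friedman, \emph{A new proof of the global Torelli theorem for K3 surfaces}, Ann. of Math. \textbf{120} (1984).

\bibitem[FS86]{FS} R. Friedman and F. Scattone, \emph{Type III degenerations of K3 surfaces}, Invent. Math. \textbf{83} (1986).

\bibitem[GK05]{GK} G. van der Geer and T. Katsura, \emph{Note on tautological classes of moduli of K3 surfaces}, Mosc. Math. J. \textbf{5} (2005).

\bibitem[HMX18]{HMX} C. Hacon, J. McKernan, and C. Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[HX13]{HX} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013).

\bibitem[Har89]{Har} M. Harris, \emph{Functorial properties of toroidal compactifications of locally symmetric varieties}, Proc. London Math. Soc. \textbf{59} (1989).

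\bibitem[HL22]{HL} K. Hulek and C. Liese, \emph{The Mori fan of the Dolgachev--Nikulin--Voisin family in genus 2}, \'Epijournal G\'eom. Alg\'ebrique \textbf{6} (2022).

\bibitem[Kar00]{Kar} K. Karu, \emph{Semistable reduction in characteristic zero for families of surfaces and threefolds}, Discrete Comput. Geom. \textbf{23} (2000).

\bibitem[Kat89]{Kat} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Kwk07]{Kwk} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).

\bibitem[Kaw94]{Kaw} Y. Kawamata, \emph{Semistable minimal models of threefolds in positive or mixed characteristic}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[KN94]{KN} Y. Kawamata and Y. Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. \textbf{118} (1994).

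\bibitem[KKMS73]{KKMS} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kol13]{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kul77]{Kul} V. Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Math. USSR Izv. \textbf{11} (1977).

\bibitem[Mau14]{Mau} D. Maulik, \emph{Supersingular K3 surfaces for large primes}, Duke Math. J. \textbf{163} (2014).

\bibitem[Mum77]{Mum} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[Oda21]{Oda} Y. Odaka, \emph{On log minimality of weak K-moduli compactifications of Calabi--Yau varieties}, arXiv:2108.03832.

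\bibitem[Ols04]{Ols} M. Olsson, \emph{Semistable degenerations and period spaces for polarized K3 surfaces}, Duke Math. J. \textbf{125} (2004).

\bibitem[PP81]{PP} U. Persson and H. Pinkham, \emph{Degeneration of surfaces with trivial canonical bundle}, Ann. of Math. \textbf{113} (1981).

\bibitem[PS08]{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem[Wah76]{Wah} J. Wahl, \emph{Equisingular deformations of normal surface singularities, I}, Ann. of Math. \textbf{104} (1976).

\end{thebibliography}

\end{document}
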